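\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\prf}{\noindent\textbf{Proof. }}
\newcommand{\enpr}{\hfill$\Box$\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rel}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\Map}{\mathrm{Map}_*}

\begin{document}

\title[Unsolvable classification of 3-types and 4-types]{Unsolvability of the classification of connected 3-types and 4-types with a given fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}


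\begin{abstract}
Connected homotopy $n$-types have several algebraic models. We prove that none of them can classify finite complexes by an algorithm, even if the fundamental group is fixed and abelian. The classification is unsolvable for 3-types with fundamental group $\Z^2$, and for 4-types with any given infinite finitely presented fundamental group, such as $\Z$. For each such group, the homeomorphism problem for closed manifolds is unsolvable in every dimension at least 10. We also show that $\pi_4$ of a finite complex with fundamental group $\Z^2$ can have unsolvable word problem.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec1}

Whitehead proposed to replace spaces by algebraic objects so that spaces and maps could be classified by calculation \cite{whi}. Suitable objects now exist in every dimension. Connected $n$-types are modelled by Loday's cat$^{n-1}$-groups \cite{lod} and by Tamsamani's weak $n$-groupoids \cite{tam}. Paoli compared these two models with each other and with Gray groupoids for $n=3$ \cite{pao}, and later extended the first comparison to all $n$ \cite{pao2}. Recent work has added a semistrict model with algebraic units \cite{ch} and a proof of the homotopy hypothesis for Grothendieck's $\infty$-groupoids \cite{oai}. Each of these theorems turns the classification of homotopy types into a problem of algebra. We ask whether that problem can be solved.

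The answer is known at two extremes. When the fundamental group is allowed to vary, the unsolvable problems of group theory make it negative \cite{mar}, \cite{bhp}. For simply connected finite complexes it is positive: there are algorithms which compute homotopy groups \cite{bro}, decide homotopy equivalence \cite{nw}, and decide whether two maps are homotopic \cite{fv}. One might therefore expect the positive results to persist when the fundamental group is fixed and well understood. To our knowledge this was undecided for $\Z$ and $\Z^2$.

We show that the expectation is false for every infinite group. Let $G$ be a finitely presented group. There is no algorithm for any of the following tasks.
\begin{itemize}
\item[i)] For $G$ infinite: to decide whether a finite 5-dimensional complex with fundamental group $G$ has the homotopy type, or the 4-type, of a certain fixed complex (Theorem \ref{the4}). If $G$ contains $\Z^2$, the same holds for 4-dimensional complexes and 3-types (Theorem \ref{the3}).
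\item[ii)] For $G$ infinite and any fixed $m\geq10$: to decide whether a closed $m$-manifold with fundamental group $G$ is homeomorphic to a certain fixed manifold. If $G$ contains $\Z^2$, then $m\geq8$ suffices (Theorem \ref{theman}).
\item[iii)] For $G$ infinite: to decide whether two pointed maps into a certain finite complex with fundamental group $G$, both trivial on $\pi_1$, are homotopic. For finite $G$ this problem is solvable (Theorem \ref{themap}).
\item[iv)] For $G$ containing $\Z^2$: to decide whether a map from $S^4$ to a certain finite complex with fundamental group $G$ is null-homotopic (Theorem \ref{thepi}).
\end{itemize}

The complexes compared in i) have the same cellular chain complex over $\Z G$. They differ only in their Whitehead products, which are the invariants that force models of 3-types to be cubical or weak. Whitehead products give rise to tensor products over $\Z$ of two $\Z G$-modules, and on such a tensor product the factors can be shifted independently. This is enough to run a register machine, however simple $G$ may be.

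The closest earlier work is that of \v{C}adek, Kr\v{c}\'al, Matou\v{s}ek, Vok\v{r}\'{\i}nek and Wagner \cite{ckmvw}. They encode quadratic Diophantine equations in Whitehead products and deduce that the extension problem for maps is unsolvable for simply connected targets; see also Anick \cite{ani}. Our equations are linear. Their linearity is what lets a solution produce a homotopy equivalence, and their unsolvability comes from the infinite rank of the homotopy groups. The encoding of a machine by maps which are affine on residue classes is due to Minsky \cite{min} and Conway \cite{con}. The simulation of machines inside modules has a long history in algebra, see \cite{ks}, \cite{umi}. The passage from complexes to manifolds is the classical one through regular neighbourhoods.

After the preliminaries of Section \ref{sec2}, we construct in Section \ref{sec3} an unsolvable membership problem in a module over $\Z[x,y]$. In Section \ref{sec4} we associate a finite complex to a linear equation in Whitehead products, in such a way that its homotopy type records whether the equation has a solution (Proposition \ref{proatt}). Section \ref{sec5} combines the two results to treat 3-types. Section \ref{sec6} gives a different construction, one dimension higher, which works for all infinite groups and does not depend on Section \ref{sec5}. Section \ref{sec7} draws the consequences for manifolds and for algebraic models, and lists the cases left open. A lemma on homotopy classes of maps is proved in the Appendix.

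%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries.}\label{sec2}

We collect here the facts about Whitehead products and algorithms which are needed later. A general reference for the former is \cite[Chapters X and XI]{gw}.

A \emph{complex} is a connected pointed CW complex, and $\wt Y$ is the universal cover of $Y$. Throughout, $G$ is a finitely presented group and $K$ is a finite 2-complex with $\pi_1K=G$. Thus $\wt K$ is homotopy equivalent to a wedge of 2-spheres.

The Whitehead product $\pi_kY\times\pi_lY\to\pi_{k+l-1}Y$, for $k,l\geq2$, is bilinear, equivariant for $\pi_1Y$, and commutative up to the sign $(-1)^{kl}$. For $a,b,c\in\pi_2Y$ it satisfies
\begin{equation}\label{jac}
[[a,b],c]+[[b,c],a]+[[c,a],b]=0.
\end{equation}
We also use the following standard facts.
\begin{itemize}
\item[a)] For simply connected $A$ and $B$, the Whitehead product gives a decomposition
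\[
\pi_3(A\vee B)=\pi_3A\oplus\pi_3B\oplus(\pi_2A\otimes\pi_2B).
\]
For $n\geq3$, the product with the class of the sphere is a split injection $\pi_2A\to\pi_n(A\vee S^{n-1})$.
\item[b)] If $H_3(\wt Y;\Q)=0$, then $\pi_3Y\otimes\Q$ is spanned by products of elements of $\pi_2Y$. For a wedge of 2-spheres it is the symmetric square of $\pi_2\otimes\Q$.
\item[c)] Attaching a cell to $Y$ along $\alpha\in\pi_nY$, where $n\geq2$, leaves the lower homotopy groups unchanged. It divides $\pi_nY$ by the $\Z[\pi_1Y]$-submodule generated by $\alpha$.
\end{itemize}

\begin{definition}\label{defpres}
Let $M$ be a free abelian group and $\rel$ a set of finite sums $\sum[a,b]$ with $a,b\in M$. A complex $Y$ is \emph{presented by} $(M,\rel)$ if $\wt Y$ is homotopy equivalent to a complex obtained from a wedge of 2-spheres with $\pi_2=M$ by attaching 4-cells along the elements of $\rel$.
\end{definition}

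In this case $\pi_2Y=M$ and $H_3(\wt Y)=0$. We write elements of the tensor algebra on $M$ as words, and we regard $\rel$ as a subset of this algebra by reading $[a,b]$ as $ab+ba$.

\begin{lemma}\label{lemah}
Let $Y$ be presented by $(M,\rel)$, and let $T$ be the quotient of the tensor algebra on $M$ by the two-sided ideal generated by $\rel$. There are homomorphisms $\kappa:\pi_kY\to T_{k-1}$, for $k\geq2$, such that $\kappa$ is the identity of $M$ for $k=2$ and
\[
\kappa[a,b]=\pm(ab+ba),\qquad \kappa[f,a]=\pm\bigl(\kappa(f)\,a-a\,\kappa(f)\bigr)
\]
for $a,b\in\pi_2Y$ and $f\in\pi_3Y$. The signs do not depend on $a,b,f$.
\end{lemma}
\prf By Adams and Hilton \cite{ah}, the ring $H_*(\Omega\wt Y)$ is the homology of a free differential algebra with a generator of degree 1 for each 2-cell and a generator of degree 3 for each 4-cell. The differential of the latter is, up to sign, the corresponding element of $\rel$. Sending the generators of degree 3 to zero gives a ring homomorphism $H_*(\Omega\wt Y)\to T$. Let $\kappa$ be its composite with the Hurewicz map $\pi_kY=\pi_{k-1}\Omega\wt Y\to H_{k-1}(\Omega\wt Y)$. The Hurewicz map takes Whitehead products to graded commutators, up to a sign depending only on the dimensions \cite{sam}.\enpr

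Finite complexes and maps are given to an algorithm as finite simplicial complexes and simplicial maps. Our sequences of complexes arise from one fixed finite complex by attaching a cell along a class which depends on an integer $e$. This class is given by an explicit expression in finitely many fixed classes, built from sums, the action of words in generators of $G$, and Whitehead products. These operations are induced by fixed maps from spheres to wedges of spheres. Hence one can compute from $e$ a simplicial representative of the class, and then a triangulated mapping cone, which is simple homotopy equivalent to the complex in question. We call such sequences, and the analogous sequences of maps, \emph{computable}. Their members come with an explicit identification of the fundamental group with $G$.

Two disjoint subsets of $\N$ are \emph{recursively inseparable} if no recursive set contains one and is disjoint from the other. There are recursively enumerable sets with this property \cite[\S7.7]{rog}.

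%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A membership problem in modules over polynomial rings.}\label{sec3}

This section is purely algebraic. We show that membership in the sum of a $\Z[x]$-submodule and a $\Z[y]$-submodule is unsolvable. We need a form of this statement which survives the passage to Laurent series.

Let $S$ be a finite set and $\Gamma$ a finite set of positive integers containing 1. Let
\[
N^+\subset N\subset\widehat N
\]
be the free modules over $\Z[t]$, over $\Z[t^{\pm1}]$ and over the field $\Q((t))$ of Laurent series, on symbols $\eps_{s,\gamma}$ with $s\in S$ and $\gamma\in\Gamma$. On the summand generated by $\eps_{s,\gamma}$, let $x$ act as $t$ and let $y$ act as $t^\gamma$. Then $N^+$ is a $\Z[x,y]$-module and $N$ is a $\Z[x^{\pm1},y^{\pm1}]$-module. For $f\in\Q((t))$, the operators $f(x)$ and $f(y)$ are defined on $\widehat N$, and all these operators commute.

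\begin{proposition}\label{promod}
One can choose $S$, $\Gamma$, elements $\omega,a_1,\dots,a_r,b_1,\dots,b_{r'}$ of $N^+$, and recursively inseparable sets $P_+,P_-\subset\N$ with the following properties.
\begin{itemize}
\item[i)] If $e\in P_+$, then $x^e\omega\in\sum_k\Z[x]\,a_k+\sum_l\Z[y]\,b_l$.
\item[ii)] If $e\in P_-$, there is a $\Q$-linear map $\phi:\widehat N\to\Q$ with $\phi(x^e\omega)=1$ and
\[
\phi(f(x)a_k)=\phi(f(y)b_l)=0\qquad\text{for all }k,\ l\text{ and }f\in\Q((t)).
\]
\end{itemize}
\end{proposition}
\prf Let $I_+,I_-$ be recursively enumerable and recursively inseparable. Register machines compute all partial recursive functions \cite[Chapter 11]{min}. So there is such a machine, with a finite set of states $S$, an initial state $s_0$ and two halting states $s_+,s_-$, which halts in $s_\pm$ on every input $w\in I_\pm$. The input is placed in the first register, and the others start at zero. Every non-halting state $s$ carries one instruction, of one of two kinds:
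\begin{itemize}
\item[(A)] add 1 to register $\nu$ and go to $s'$;
\item[(B)] if register $\nu$ is not zero, subtract 1 from it and go to $s'$; otherwise go to $s''$.
\end{itemize}
Choose distinct primes $p_1=2,p_2,\dots$ for the registers, and one more prime $p$, which will count the steps. Define a partial map $F$ on $S\times\Z$ by
\[
F(s,m)=
\begin{cases}
(s',\,p\,p_\nu m)&\text{in case (A)},\\
(s',\,p\,m/p_\nu)&\text{in case (B), if }p_\nu\mid m,\\
(s'',\,p\,m)&\text{in case (B), if }p_\nu\nmid m.
\end{cases}
\]
It is undefined at the halting states. The orbit of $(s_0,2^w)$ follows the computation on input $w$, with the content of register $\nu$ appearing as the exponent of $p_\nu$. Splitting $\Z$ into residue classes, we see that $F$ is the union of finitely many rules
\begin{equation}\label{rule}
(s,\alpha n+i)\longmapsto(s',\beta n+j)\qquad(n\in\Z),
\end{equation}
with $0\leq i<\alpha$, $\beta\geq1$ and $j\geq0$.

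Let $\Gamma$ consist of 1 and of all the numbers $\alpha,\beta$ which occur. Let the $a_k$ be the elements $\eps_{s,\gamma}-\eps_{s,1}$ together with $\eps_{s_+,1}$. Let the $b_l$ be the elements
\[
t^i\eps_{s,\alpha}-t^j\eps_{s',\beta},
\]
one for each rule (\ref{rule}). Applying $y^n$ to such an element gives $t^{\alpha n+i}\eps_{s,\alpha}-t^{\beta n+j}\eps_{s',\beta}$. Put $\omega=\eps_{s_0,1}$ and $P_\pm=\{2^w:w\in I_\pm\}$. The sets $P_\pm$ are recursively inseparable.

\smallskip\noindent i) We compute modulo $\sum\Z[x]a_k+\sum\Z[y]b_l$, with $m\geq0$. The class of $t^m\eps_{s,\gamma}$ does not depend on $\gamma$, and it is zero if $s=s_+$. It does not change when $(s,m)$ is replaced by $F(s,m)$. If $e\in P_+$, the orbit of $(s_0,e)$ reaches the state $s_+$. So the class of $x^e\omega=t^e\eps_{s_0,1}$ is zero.

\smallskip\noindent ii) If $e\in P_-$, the orbit of $(s_0,e)$ ends at a pair $(s_-,m_0)$ with $m_0>0$. Let $C\subset S\times\Z$ be the set of all pairs whose orbit ends there. The map $F$ raises the $p$-adic valuation of a non-zero second coordinate by one, and it keeps a zero coordinate zero. So the orbits in $C$ have bounded length. Each pair has finitely many preimages under $F$, and therefore $C$ is finite.

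Let $\phi$ send an element of $\widehat N$ to the sum of its coefficients at the monomials $t^m\eps_{s,\gamma}$ with $(s,m)\in C$ and $\gamma\in\Gamma$. Then $\phi(x^e\omega)=1$. The set $C$ contains no pair with state $s_+$. A pair in the domain of $F$ belongs to $C$ if and only if its image does. Hence $\phi$ vanishes on $x^na_k$ and $y^nb_l$ for all $n\in\Z$. Since $C$ is finite, only finitely many terms of a Laurent series $f$ contribute to $\phi(f(x)a_k)$ or $\phi(f(y)b_l)$, so these vanish too.\enpr

The data of Proposition \ref{promod} are fixed from now on.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The complex of a linear problem.}\label{sec4}

We now explain how an equation $\sum_i[f_i,q_i]=d$, with unknown homotopy classes $f_i$, can be turned into a question about homotopy types.

\begin{definition}\label{deflin}
Let $n=3$ or $4$. A \emph{linear problem of level $n$} consists of a finite complex $Y$ of dimension at most 4 with $H_3(\wt Y;\Q)=0$, and of finitely many classes $q_i\in\pi_{n+1-k_i}Y$, where $2\leq k_i\leq n-1$. We require that those $q_i$ which lie in $\pi_2Y$ span a subspace of $\pi_2Y\otimes\Q$ of dimension at least two. Put
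\[
J=\sum_i\,[\pi_{k_i}Y,\,q_i]\ \subset\ \pi_nY.
\]
Let $d\in\pi_nY$ be a sum of iterated Whitehead products of elements of $\pi_2Y$. We call $d$ \emph{solvable} if $d\in J$. We call it \emph{obstructed} if some homomorphism $\pi_nY\to\Q$ vanishes on $J$ but not on $d$.
\end{definition}

Given a linear problem, let $Y^+$ be the 4-skeleton of $Y\times S^2$. It retracts onto $Y$, it has the same homotopy groups as $Y\times S^2$ in dimensions at most 3, and $H_3(\wt{Y^+};\Q)=0$. The factor $S^2$ serves to make $\pi_2Y^+$ recognizable after further spheres are added. Let
\[
W=Y^+\vee\bigvee_iS^{k_i},
\]
and let $u_i\in\pi_{k_i}W$ be the class of the $i$-th sphere. We define $X(d)$ by attaching an $(n+1)$-cell to $W$ along
\[
\alpha_d=\sum_i[u_i,q_i]-d.
\]
This is a finite complex of dimension $n+1$ with the same fundamental group as $Y$.

\begin{proposition}\label{proatt}
Consider a linear problem of level $n$.
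\begin{itemize}
\item[i)] If $d$ is solvable, then $X(d)$ is simple homotopy equivalent to $X(0)$.
\item[ii)] If $d$ is obstructed, then $X(d)$ and $X(0)$ have different $n$-types.
\end{itemize}
\end{proposition}
\prf i) Write $d=\sum[f_i,q_i]$. Consider the self-map of $W$ which is the identity on $Y^+$ and sends $u_i$ to $u_i-f_i$. It induces the identity on the cellular chain complex of the pair $(\wt W,\wt{Y^+})$, so it is a simple homotopy equivalence. It sends $\alpha_0$ to $\alpha_d$. Hence it extends to a simple homotopy equivalence $X(0)\to X(d)$.

\smallskip\noindent ii) For a complex $X$ put $L_k(X)=\pi_kX\otimes\Q$. Let $L(X)$ be the sum of these spaces for $2\leq k\leq n$, together with the Whitehead products which land in this range. It depends only on the $n$-type of $X$. Write $\pi=\pi_1Y$. The space $\wt W$ is homotopy equivalent to the wedge of $\wt{Y^+}$ with spheres representing the classes $gu_i$, for $g\in\pi$. For $\lambda=\sum\lambda_gg\in\Q\pi$ we have
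\begin{equation}\label{transl}
\lambda\alpha_d=\sum_{g,i}\lambda_g[gu_i,gq_i]-\lambda d.
\end{equation}
The first two steps below hold for every $d$, including $d=0$.

\smallskip\noindent\emph{Step 1. The map $L(Y^+)\to L(X(d))$ is injective.}

Since $Y^+$ is a retract of $W$, by fact c) it is enough to show that $\lambda\alpha_d\in L_n(Y^+)$ implies $\lambda=0$. Suppose that $\lambda\alpha_d\in L_n(Y^+)$. Then $\lambda\alpha_0$ also lies in $L_n(Y^+)$. It is killed by the retraction $W\to Y^+$ which collapses the spheres, so $\lambda\alpha_0=0$.

Choose $i$ such that $q_i$ is a non-zero element of $L_2(Y)$; then $k_i=n-1$. Given $g\in\pi$, collapse all the spheres added to $\wt{Y^+}$ except $gu_i$. By (\ref{transl}) we get $\lambda_g[gu_i,gq_i]=0$ in $L_n(\wt{Y^+}\vee S^{n-1})$. By fact a), $\lambda_g=0$.

\smallskip\noindent\emph{Step 2. The subspace $E=L_2(Y^+)$ of $L_2(X(d))$ is spanned by the elements $a\in L_2(X(d))$ such that $[a,b]=0$ for some non-zero $b\in L_2(X(d))$.}

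We have $E=L_2(Y)\oplus L_2(S^2)$. Both summands are non-zero, and their product vanishes. So $E$ is spanned by elements with the stated property.

For the converse, write $L_2(X(d))=E\oplus U$, where $U$ has as basis the $gu_i$ with $k_i=2$. Suppose that $[a,b]=0$ and that the component $a_U$ of $a$ in $U$ is not zero. We must show that $b=0$. By facts a) and b), the space $L_3(W)$ has direct summands $\mathrm{Sym}^2U$ and $U\otimes E$, with a complement containing $L_3(Y^+)$. In $L_3(W)$ we have $[a,b]=0$ if $n=4$, and $[a,b]=\lambda\alpha_d$ for some $\lambda$ if $n=3$. In both cases the component of $[a,b]$ in $\mathrm{Sym}^2U$ vanishes. Thus $a_Ub_U=0$, so $b_U=0$.

The component of $[a,b]$ in $U\otimes E$ is then $a_U\otimes b$. If $n=4$ it vanishes, so $b=0$. If $n=3$ we have
\[
a_U\otimes b=\sum_{g,i}\lambda_g\,gu_i\otimes gq_i.
\]
If some $\lambda_g$ were non-zero, all the $gq_i$ would be multiples of $b$, contrary to Definition \ref{deflin}. So $\lambda=0$, and again $b=0$.

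\smallskip\noindent\emph{Step 3. If $X(d)$ and $X(0)$ have the same $n$-type, then $d$ is not obstructed.}

Let $\varphi:L(X(d))\to L(X(0))$ be an isomorphism preserving products. Let $L'\subset L(Y^+)$ be the subspace generated by $E$ under Whitehead products. By fact b) it contains $L_2(Y^+)$ and $L_3(Y^+)$, hence all the $q_i$. It also contains $d$. By Step 1 we may regard $L'$ as a subspace of both $L(X(d))$ and $L(X(0))$. By Step 2, $\varphi(E)=E$. Hence $\varphi$ restricts to an automorphism $\psi$ of $L'$.

The retraction $W\to Y^+$ kills $\alpha_0$, so it extends to a retraction $\rho:X(0)\to Y^+$. In $L(X(d))$ we have $d=\sum[u_i,q_i]$. Applying $\rho_*\varphi$ gives
\[
\psi(d)=\sum_i[\rho_*\varphi(u_i),\psi(q_i)].
\]
Since $k_i\leq3$, the element $\rho_*\varphi(u_i)$ lies in $L'$, so it equals $\psi(f_i)$ for some $f_i\in L'$. Therefore $d=\sum[f_i,q_i]$ in $L(Y^+)$. Projecting to $Y$, we find that $d\in J\otimes\Q$. So $d$ is not obstructed.\enpr

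\begin{remark}\label{remlin}
The class $\alpha_d$ is a sum of Whitehead products of classes from the 3-skeleton of $W$. We may therefore choose the attaching map so that the new cell has zero boundary in the cellular chain complex of the universal cover. This chain complex is then independent of $d$, and so is the $(n-1)$-type of $X(d)$. Note also that the proof of ii) does not require $\varphi$ to be equivariant. Thus, for obstructed $d$, even the universal covers of $X(d)$ and $X(0)$ have different rational homotopy types.
\end{remark}

A linear problem also governs a question about maps.

\begin{lemma}\label{lemmap}
Given a linear problem of level 4, there are a finite 4-dimensional complex $Z$ with a single 4-cell and a pointed map $g_0:Z\to Y$, trivial on $\pi_1$, with the following property. If $g_d$ is obtained from $g_0$ by adding $d\in\pi_4Y$ on the 4-cell, then $g_d$ is pointed homotopic to $g_0$ if and only if $d\in J$.
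\end{lemma}
The proof is given in the Appendix.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From modules to connected 3-types.}\label{sec5}

Throughout this section $G$ contains a subgroup $H\cong\Z^2$. We call its generators $x$ and $y$, so that $N$ is a $\Z H$-module. Put
\[
A=\sum_k\Z[x^{\pm1}]\,a_k,\qquad B=\sum_l\Z[y^{\pm1}]\,b_l.
\]
If $e\in P_+$, then $x^e\omega\in A+B$. If $e\in P_-$, the map $\phi$ of Proposition \ref{promod} vanishes on $A+B$ and takes the value 1 on $x^e\omega$.

\begin{lemma}\label{lemreal}
Let $C_1,\dots,C_m$ be infinite cyclic subgroups of $G$ and let
\[
M=\pi_2K\oplus\bigoplus_j\Z[G/C_j].
\]
Let $\rel_0$ be a finite set of sums $\sum[a,b]$ with $a,b\in M$. There is a finite complex $Y$ of dimension at most 4, with $\pi_1Y=G$ and $\pi_2Y=M$ as a $G$-module, which is presented by $M$ and the $G$-translates of $\rel_0$.
\end{lemma}
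\prf For each $j$, glue $S^1\times S^2$ to $K$ along $S^1\times\{*\}$, by a loop which generates $C_j$. In the universal cover this glues on one copy of $\R\times S^2$, along $\R\times\{*\}$, for each element of $G/C_j$. So the universal cover is homotopy equivalent to a wedge of 2-spheres with $\pi_2=M$. Now attach one 4-cell for each element of $\rel_0$.\enpr

When we apply this lemma, the $C_j$ lie in $H$. We give $M$ the basis formed by the cosets and by a basis of $\pi_2K$. The submodules $\Z[H/C_j]$ are spanned by basis elements, and an element of $G$ outside $H$ moves these basis elements out of $H/C_j$.

\begin{theorem}\label{the3}
Let $G$ be a finitely presented group containing $\Z^2$. There are a finite complex $X_*$ and a computable sequence of finite complexes $X_e$, $e\in\N$, all of dimension 4 and with fundamental group $G$, such that:
\begin{itemize}
\item[i)] if $e\in P_+$, then $X_e$ is simple homotopy equivalent to $X_*$;
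\item[ii)] if $e\in P_-$, then $X_e$ and $X_*$ have different 3-types.
\end{itemize}
Hence no algorithm decides whether a finite 4-dimensional complex with fundamental group $G$ has the 3-type of $X_*$, or whether it has the homotopy type of $X_*$.
\end{theorem}
\prf Consider the $\Z H$-modules
\[
M_1=\bigoplus_{k=0}^{r}\Z[H/\langle y\rangle]\,z_k,\qquad
M_2=\bigoplus_{l=0}^{r'}\Z[H/\langle x\rangle]\,z'_l .
\]
We have $x^iy^j(z_k\otimes z'_l)=x^iz_k\otimes y^jz'_l$. So $M_1\otimes_\Z M_2$, with the diagonal action, is a free $\Z H$-module on the elements $z_k\otimes z'_l$. Define a $\Z H$-linear map $\theta:M_1\otimes M_2\to N$ by
\[
\theta(z_k\otimes z'_0)=a_k,\qquad \theta(z_0\otimes z'_l)=b_l,\qquad \theta(z_1\otimes z'_1)=\omega
\]
for $k,l\geq1$, and by zero on the remaining generators. Then
\begin{equation}\label{AB}
\theta(M_1\otimes z'_0)=A,\qquad\theta(z_0\otimes M_2)=B.
\end{equation}

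As $\Z H$ is Noetherian, $\ker\theta$ is finitely generated. Let $\rel_0$ be a finite set of generators, with $m_1\otimes m_2$ read as $[m_1,m_2]$. Let $Y$ be given by Lemma \ref{lemreal}, where $M$ is the sum of $\pi_2K$ and the $G$-modules induced from $M_1$ and $M_2$. The classes $q_1=z'_0$ and $q_2=z_0$ form a linear problem of level 3. Put
\[
d_e=[x^ez_1,z'_1].
\]

Let $e\in P_+$. By (\ref{AB}) there are $f_1\in M_1$ and $f_2\in M_2$ with
\[
x^ez_1\otimes z'_1-f_1\otimes z'_0-z_0\otimes f_2\in\ker\theta .
\]
The Whitehead product $M_1\otimes M_2\to\pi_3Y$ vanishes on $\ker\theta$. So $d_e=[f_1,q_1]+[f_2,q_2]$ is solvable.

Let $e\in P_-$. Define a homomorphism $\chi:M\otimes M\to\Q$ on words in the basis. Put $\chi(m_1m_2)=\phi\theta(m_1\otimes m_2)$ if $m_1\in M_1$ and $m_2\in M_2$, and let $\chi$ be zero on all other words. It vanishes on the $H$-translates of $\rel_0$, since these come from $\ker\theta$. It vanishes on the other translates, since they involve no letter from $M_1$. So Lemma \ref{lemah} gives a homomorphism $\chi\kappa:\pi_3Y\to\Q$.

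Let $f\in M$ have components $f_1\in M_1$ and $f_2\in M_2$. By (\ref{AB}),
\[
\chi\kappa[f,q_1]=\pm\phi\theta(f_1\otimes z'_0)=0,\qquad
\chi\kappa[f,q_2]=\pm\phi\theta(z_0\otimes f_2)=0.
\]
On the other hand $\chi\kappa(d_e)=\pm\phi(x^e\omega)=\pm1$. So $d_e$ is obstructed.

By Proposition \ref{proatt}, the complexes $X_*=X(0)$ and $X_e=X(d_e)$ satisfy i) and ii). An algorithm of either kind mentioned in the statement, applied to the $X_e$, would separate $P_+$ from $P_-$.\enpr

One dimension higher, the same module makes a homotopy group itself impossible to compute.

\begin{theorem}\label{thepi}
Let $G$ be a finitely presented group containing $\Z^2$. There is a finite 4-dimensional complex $Y$ with fundamental group $G$ such that no algorithm decides whether a given map $S^4\to Y$ is null-homotopic.
\end{theorem}
\prf The module $N$ is a direct sum of permutation modules $\Z[H/\langle x^\gamma y^{-1}\rangle]$. Apply Lemma \ref{lemreal} to the sum $M$ of $\pi_2K$ and the $G$-module induced from
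\[
N\oplus\Z[H/\langle x\rangle]\,z\oplus\Z[H/\langle y\rangle]\,z',
\]
with $\rel_0$ consisting of $[z,z']$, the $[z,a_k]$ and the $[z',b_l]$. Consider the homomorphism
\[
\tau:N\to\pi_4Y,\qquad\tau(v)=[[z',v],z].
\]
Since $z$ is fixed by $x$ and $z'$ by $y$, we have $[z,A]=0$ and $[z',B]=0$ in $\pi_3Y$. Since $[z,z']=0$, the identity (\ref{jac}) gives $\tau(v)=-[[v,z],z']$. So $\tau$ vanishes on $A+B$, and $\tau(x^e\omega)=0$ for $e\in P_+$.

Let $e\in P_-$. Define $\chi:M^{\otimes3}\to\Q$ by $\chi(z\,v\,z')=\phi(v)$ for $v$ in the basis of $N$, and by zero on all other words in the basis. We check that $\chi$ vanishes on the ideal of Lemma \ref{lemah}.

A translate of $[z,z']$ contributes nothing, since $z$ and $z'$ are not adjacent in $z\,v\,z'$. A translate $[gz,ga_k]$ can contribute only through $gz\cdot ga_k\cdot z'$ with $gz=z$. In that case $g\in\langle x\rangle$, so the contribution is $\phi(ga_k)=0$. The translates of $[z',b_l]$ are treated symmetrically.

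Thus $\chi\kappa$ is defined, and $\chi\kappa\tau(x^e\omega)=\pm\phi(x^e\omega)\neq0$. So the computable sequence $\tau(x^e\omega)$ is zero on $P_+$ and non-zero on $P_-$.\enpr

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A second construction, for all infinite fundamental groups.}\label{sec6}

In Section \ref{sec5} the operators $x$ and $y$ were elements of $G$. Here $G$ is any infinite finitely presented group; it may be cyclic, and it need not have elements of infinite order. We let $x$ and $y$ act through one element of the group ring, applied to two different spheres.

Choose a finite symmetric generating set $\Sigma$ of $G$ and put
\[
\mu=1+\sum_{g\in\Sigma}g\ \in\ \Z G.
\]

\begin{lemma}\label{lemxi}
There is a $\Q$-linear map $\Q G\to\Q((t))$, $\lambda\mapsto\xi_\lambda$, such that $\xi_1=1$ and $\xi_{\lambda\mu}=t\,\xi_\lambda$ for all $\lambda$.
\end{lemma}
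\prf The coefficients of $\mu$ are non-negative, so the support of $\mu^i$ is the ball of radius $i$ in the word metric. These balls increase strictly because $G$ is infinite. Hence the powers of $\mu$ are linearly independent.

Make $\Q G$ a $\Q[t]$-module by letting $t$ act as right multiplication by $\mu$. The submodule generated by 1 is free. The $\Q[t]$-module $\Q((t))$ is divisible, hence injective. So the map $\mu^i\mapsto t^i$ extends to $\Q G$.\enpr

Choose $c\geq\max\Gamma$ so large that $\omega$, the $a_k$ and the $b_l$ lie in the subgroup $D\subset N^+$ with basis
\[
t^j\eps_{s,\gamma}\qquad(0\leq j\leq c,\ s\in S,\ \gamma\in\Gamma).
\]
The kernel of the natural map $\Z[x,y]\otimes D\to N^+$ is generated, as a $\Z[x,y]$-module, by the elements
\begin{align}
x\otimes h-1\otimes xh&\qquad(h=t^j\eps_{s,\gamma},\ 0\leq j<c),\label{relx}\\
y\otimes h-1\otimes yh&\qquad(h=\eps_{s,\gamma}).\label{rely}
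\end{align}
Indeed, the quotient by (\ref{relx}) is free on the $\eps_{s,\gamma}$, and in it (\ref{rely}) says that $y\eps_{s,\gamma}=x^\gamma\eps_{s,\gamma}$.

Let $S_D$ be a wedge of 2-spheres with $\pi_2S_D=D$. The complex $(K\times S_D)\vee S^2\vee S^2$ has second homotopy group
\[
M=\pi_2K\oplus D\oplus\Z G\,v\oplus\Z G\,v',
\]
where $v,v'$ are the classes of the last two spheres and $G$ acts trivially on $D$. Define $Y$ by attaching 4-cells to this complex along the classes
\begin{align}
[h,\mu v]-[xh,v]&\qquad(h\text{ as in (\ref{relx})}),\label{topx}\\
[h,\mu v']-[yh,v']&\qquad(h\text{ as in (\ref{rely})}).\label{topy}
\end{align}
Then $Y$ is finite and 4-dimensional, with $\pi_1Y=G$. It is presented by $M$, the $G$-translates of (\ref{topx}) and (\ref{topy}), and products of elements of $\pi_2K$ with elements of $D$. As $G$ fixes $D$, acting by $\lambda\in\Z G$ on (\ref{topx}) and (\ref{topy}) gives, for the respective $h$,
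\begin{equation}\label{shift}
[h,\lambda\mu v]=[xh,\lambda v],\qquad[h,\lambda\mu v']=[yh,\lambda v']\qquad\text{in }\pi_3Y.
\end{equation}

We take as the classes $q_i$ the basis elements of $D$, which lie in $\pi_2Y$, and the classes $[a_k,v']$ and $[b_l,v]$, which lie in $\pi_3Y$. This is a linear problem of level 4, with
\[
J=[\pi_3Y,D]+\sum_k[[a_k,v'],\pi_2Y]+\sum_l[[b_l,v],\pi_2Y].
\]

\begin{proposition}\label{pro4}
The class $d_e=[[\omega,\mu^ev],v']\in\pi_4Y$ is solvable for $e\in P_+$ and obstructed for $e\in P_-$.
\end{proposition}
\prf Define a homomorphism of abelian groups $\sigma:\Z[x,y]\otimes D\to\pi_4Y/J$ by
\begin{equation}\label{sig1}
\sigma(x^iy^j\otimes h)=[[h,\mu^iv],\mu^jv'].
\end{equation}
Since $[[\mu^iv,\mu^jv'],h]\in J$, the identity (\ref{jac}) gives a second formula,
\begin{equation}\label{sig2}
\sigma(x^iy^j\otimes h)=-[[h,\mu^jv'],\mu^iv].
\end{equation}
By (\ref{sig1}) and (\ref{shift}), $\sigma$ kills all $\Z[x,y]$-multiples of (\ref{relx}). By (\ref{sig2}) and (\ref{shift}), it kills all multiples of (\ref{rely}). So $\sigma$ factors through $N^+$. It kills $x^ia_k$ by (\ref{sig2}), and $y^jb_l$ by (\ref{sig1}). It sends $x^e\omega$ to the class of $d_e$. If $e\in P_+$, Proposition \ref{promod} i) now shows that $d_e\in J$.

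Let $e\in P_-$, and let $\phi$ be as in Proposition \ref{promod} ii). Define $\chi:M^{\otimes3}\to\Q$ on the summand $\Z Gv\otimes D\otimes\Z Gv'$ by
\[
\chi(\lambda v\cdot h\cdot\lambda'v')=\phi\bigl(\xi_\lambda(x)\,\xi_{\lambda'}(y)\,h\bigr).
\]
Let $\chi$ be zero on every other triple tensor product of the four summands of $M$.

We check that $\chi$ vanishes on the ideal of Lemma \ref{lemah}. The relations involving $\pi_2K$ contribute nothing. Let $R=[h,g\mu v]-[xh,gv]$ be a translate of (\ref{topx}). Then $\chi(m\cdot R)=0$ for all $m\in M$, because no word in $m\cdot R$ ends in $\Z Gv'$. Moreover $\chi(R\cdot m)$ depends only on the component $\lambda'v'$ of $m$, and
\[
\chi(R\cdot\lambda'v')=\phi\bigl(\xi_{g\mu}(x)\,\xi_{\lambda'}(y)\,h-\xi_g(x)\,\xi_{\lambda'}(y)\,xh\bigr)=0
\]
by Lemma \ref{lemxi}. The translates of (\ref{topy}) are treated symmetrically. So we have a homomorphism $\chi\kappa:\pi_4Y\to\Q$.

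For $f\in\pi_3Y$ and $h\in D$, every word in $\kappa(f)h-h\kappa(f)$ begins or ends in $D$. Hence $\chi\kappa[f,h]=0$. For $f\in M$ with components $\lambda v$ and $\lambda'v'$, we use $\xi_1=1$ to find
\[
\chi\kappa[[a_k,v'],f]=\pm\phi(\xi_\lambda(x)a_k)=0,\qquad
\chi\kappa[[b_l,v],f]=\pm\phi(\xi_{\lambda'}(y)b_l)=0.
\]
Thus $\chi\kappa$ vanishes on $J$. Finally $\xi_{\mu^e}=t^e$, so $\chi\kappa(d_e)=\pm\phi(x^e\omega)=\pm1$.\enpr

Propositions \ref{proatt} and \ref{pro4}, with $X_*=X(0)$ and $X_e=X(d_e)$, give our main result.

\begin{theorem}\label{the4}
Let $G$ be an infinite finitely presented group. There are a finite complex $X_*$ and a computable sequence of finite complexes $X_e$, $e\in\N$, all of dimension 5 and with fundamental group $G$, such that:
\begin{itemize}
\item[i)] if $e\in P_+$, then $X_e$ is simple homotopy equivalent to $X_*$;
\item[ii)] if $e\in P_-$, then $X_e$ and $X_*$ have different 4-types.
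\end{itemize}
Hence no algorithm decides whether a finite 5-dimensional complex with fundamental group $G$ has the 4-type of $X_*$, or whether it has the homotopy type of $X_*$.\enpr
\end{theorem}

For maps, the same linear problem gives an exact criterion.

\begin{theorem}\label{themap}
Let $G$ be a finitely presented group. Consider the problem of deciding whether two pointed maps $Z\to Y$, both trivial on $\pi_1$, are pointed homotopic, where $Z$ and $Y$ are finite complexes and $\pi_1Y=G$. This problem is solvable if and only if $G$ is finite. If $G$ is infinite, it is already unsolvable for one fixed pair of 4-dimensional complexes.
\end{theorem}
\prf Filakovsk\'y and Vok\v{r}\'{\i}nek \cite{fv} give an algorithm which decides pointed homotopy of maps between finite complexes when the target is simply connected. If $G$ is finite, we lift both maps to the finite complex $\wt Y$ and apply this algorithm.

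If $G$ is infinite, take $Y$ as above and $Z$ as in Lemma \ref{lemmap}. By Proposition \ref{pro4}, the computable sequence of maps $g_{d_e}$ is pointed homotopic to $g_0$ for $e\in P_+$, and is not for $e\in P_-$.\enpr

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The consequences for manifolds and for algebraic models}\label{sec7}

The equivalences in Theorems \ref{the3} and \ref{the4} are simple, and the inequivalences are visible in a low $n$-type. Together these two features allow us to pass to manifolds.

We use the following case of Wall's classification of thickenings in the stable range \cite[\S5]{wal}. If two finite simplicial complexes of dimension $k\geq3$ are simple homotopy equivalent, and both are embedded piecewise linearly in $\R^{m+1}$ with $m\geq2k$, then their regular neighbourhoods are PL homeomorphic.

\begin{theorem}\label{theman}
Let $G$ be a finitely presented group. Suppose that $G$ is infinite and $m\geq10$, or that $G$ contains $\Z^2$ and $m\geq8$. There is a closed orientable PL $m$-manifold $V_*$ with fundamental group $G$ such that no algorithm decides whether a given closed triangulated $m$-manifold with fundamental group $G$ is homeomorphic to $V_*$. The same holds for PL homeomorphism and for homotopy equivalence.
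\end{theorem}
\prf Let $X_*$ and $X_e$ be as in Theorem \ref{the4}, with $n=4$, in the first case. Let them be as in Theorem \ref{the3}, with $n=3$, in the second. They have dimension $k=n+1$, and $m\geq2k$. Embed them linearly in $\R^{m+1}$ by placing their vertices on the moment curve. Let $V_*$ and $V_e$ be the boundaries of regular neighbourhoods. A triangulation of $V_e$ can be computed from $e$.

By general position, the inclusion of $V_e$ in the regular neighbourhood of $X_e$ is $(m-k)$-connected, and $m-k\geq n+1$. So $V_e$ has the $n$-type of $X_e$, and in particular it has fundamental group $G$. The same applies to $V_*$.

If $e\in P_+$, then $V_e$ is PL homeomorphic to $V_*$ by Wall's theorem. If $e\in P_-$, then $V_e$ and $V_*$ have different $n$-types, so they are not homotopy equivalent. An algorithm for any of the three relations would therefore separate $P_+$ from $P_-$.\enpr

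We return to the question of the Introduction. In each of the models mentioned there, two objects are weakly equivalent exactly when they represent the same $n$-type. To compute in such a model one must describe some of its objects by finite data, for instance by generators and relations. Call a system of finite descriptions \emph{adequate} if there is an algorithm which, given a finite complex, produces a description of an object representing its $n$-type.

\begin{corollary}\label{cormod}
Fix a model of connected $n$-types and an adequate system of finite descriptions for it. Let $G$ be a finitely presented group. Suppose that $n\geq4$ and $G$ is infinite, or that $n=3$ and $G$ contains $\Z^2$. Then no algorithm decides whether two descriptions of objects with fundamental group $G$ define weakly equivalent objects.
\end{corollary}
\prf Applied to the descriptions obtained from $X_e$ and $X_*$, such an algorithm would separate $P_+$ from $P_-$.\enpr

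For $n=3$ this covers cat$^2$-groups, Gray groupoids, Tamsamani's weak 3-groupoids and the two semistrict models of \cite{pao}, for every adequate way of describing their objects.

\begin{remark}
Our results leave several cases open. We have not treated the classification of homotopy types with a finite non-trivial fundamental group; by Theorem \ref{the4} and \cite{nw}, these are the only fundamental groups which remain. We do not know whether the classification of finite complexes is solvable up to 2-type when $\pi_1=\Z^2$, or up to 3-type when $\pi_1=\Z$. Nor do we claim that the dimensions in Theorem \ref{theman} are the smallest possible.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Appendix}

\noindent\textbf{Proof of Lemma \ref{lemmap}}

\smallskip
The computation is an instance of the method of Barcus and Barratt \cite{bb}. Put $j_i=k_i-1$ and $l_i=5-k_i$, so that $j_i+l_i=4$ and $q_i\in\pi_{l_i}Y$. Let
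\[
Z'=\bigvee_i\,(S^{j_i}\vee S^{l_i}),
\]
and let $\beta_i\in\pi_3Z'$ be the attaching map of the top cell of $S^{j_i}\times S^{l_i}$. Define $Z$ by attaching a 4-cell to $Z'$ along $\beta=\sum\beta_i$.

Let $g:Z'\to Y$ be constant on each $S^{j_i}$ and represent $q_i$ on $S^{l_i}$. On the $i$-th summand, $g$ extends over $S^{j_i}\times S^{l_i}$ by means of the second projection. So $g$ kills every $\beta_i$, and it extends to a map $g_0:Z\to Y$. Since $l_i\geq2$, this map is trivial on $\pi_1$.

Consider the fibre sequence
\[
\Map(Z,Y)\longrightarrow\Map(Z',Y)\overset{\beta^*}{\longrightarrow}\Map(S^3,Y).
\]
It shows that $g_d$ is pointed homotopic to $g_0$ if and only if $d$ lies in the image of the homomorphism
\[
\partial:\ \pi_1(\Map(Z',Y),g)\cong\prod_i(\pi_{j_i+1}Y\times\pi_{l_i+1}Y)\longrightarrow\pi_4Y
\]
induced by $\beta^*$. Now $\partial=\sum\partial_i$, where $\partial_i$ is induced by $\beta_i$ and depends only on the $i$-th factor. Its value on a self-homotopy of $g$ is the obstruction to extending that homotopy over $S^{j_i}\times S^{l_i}$. We compute $\partial_i$, dropping the index $i$.

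A self-homotopy coming from $\pi_{l+1}Y$ extends by means of the second projection. So $\partial$ vanishes on $\pi_{l+1}Y$.

For a self-homotopy coming from $f\in\pi_{j+1}Y$, we may assume by naturality that $Y=S^{j+1}\vee S^l$ and that $f$ and $q$ are the two inclusions. The homotopy is then a restriction of the quotient map
\[
S^j\times S^l\times[0,1]\longrightarrow S^{j+1}\times S^l,
\]
which has degree $\pm1$ on the top cell. So the obstruction to extending it with values in $Y$ is, up to sign, the attaching map of the top cell of $S^{j+1}\times S^l$. That is, $\partial f=\pm[f,q]$.

Since $j_i+1=k_i$, the image of $\partial$ is $\sum_i[\pi_{k_i}Y,q_i]=J$.\enpr

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
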